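\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{{\cal P}}

\begin{document}
\title{Extremal solutions of non-variational elliptic equations\\ with discontinuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gelfand-type problem
\begin{equation}
\tag{P} -F(D^2u,\nabla u,x)=\lambda f(u)\quad\mbox{in}\quad\Omega,\qquad u=0\quad\mbox{on}\quad\partial\Omega,
\end{equation}
where $\Omega\subset\R^N$ is a bounded $C^{1,1}$ domain and $f$ is continuous, positive, nondecreasing and superlinear. The operator $F$ is a linear operator in nondivergence form with VMO coefficients, or a small fully nonlinear perturbation of one. We prove that the extremal solution of (P) is bounded in the optimal range $N\le 9$. Neither $F$ nor $f$ is assumed to be convex or differentiable. We also show that the underlying estimate for minimal solutions is false for stable solutions, and that the Lipschitz condition on the coefficients in the known estimate for stable solutions cannot be replaced by any weaker modulus of continuity.
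\end{abstract}

\section{Introduction}
We consider the Dirichlet problem
\begin{equation}
\label{eq:1.1}
\left\{
\begin{array}{ll}
-F[u]=\lambda f(u) & \quad\mbox{in}\quad\Omega,\vspace{3pt}\\
u=0 & \quad\mbox{on}\quad\partial\Omega,
\end{array}
\right.
\qquad F[u]:=F(D^2u,\nabla u,x),
\end{equation}
where $N\ge2$, $\Omega$ is a bounded $C^{1,1}$ domain in $\R^N$, $\lambda>0$ and
\begin{equation}
\label{eq:1.2}
f:\R\to[0,\infty)\ \mbox{is continuous and nondecreasing}.
\end{equation}
We assume that $F$ is Borel measurable, that $F(0,0,x)=0$ and that
\begin{equation}
\label{eq:1.3}
\big|F(X,\xi,x)-F(X',\xi',x)-\tr\big(A(x)(X-X')\big)\big|\le\epsilon|X-X'|+K|\xi-\xi'|.
\end{equation}
Here $A$ is a measurable field of symmetric matrices on $\R^N$ such that
\begin{equation}
\label{eq:1.4}
\Lambda^{-1}I\le A\le\Lambda I,\qquad
\frac1{|B|}\int_B|A-A_B|\,dx\le\epsilon\quad\mbox{for all balls $B$ of radius at most $r_0$},
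\end{equation}
where $A_B$ is the mean of $A$ on $B$. The number $\epsilon>0$ will be small, while $\Lambda\ge1$, $K\ge0$ and $r_0>0$ are arbitrary. For positive superlinear $f$ we find a constant $\lambda^*\in(0,\infty)$ with the following properties:
\begin{itemize}
\item[(a)] there is a minimal solution of \eqref{eq:1.1} for $0<\lambda<\lambda^*$;
\item[(b)] there is no solution of \eqref{eq:1.1} for $\lambda>\lambda^*$.
\end{itemize}
The limit of the minimal solutions as $\lambda\uparrow\lambda^*$ is called the extremal solution. Our main result is:
\begin{itemize}
\item[(c)] if $N\le9$, then the extremal solution is bounded and solves \eqref{eq:1.1} with $\lambda=\lambda^*$.
\end{itemize}

Let us describe what is known about assertion~(c). For the Laplacian and $f(u)=e^u$ it is due to Joseph and Lundgren \cite{JL} in a ball, where it fails for $N\ge10$, and to Crandall and Rabinowitz \cite{CR} in general domains. Brezis \cite{B} asked whether it holds for all convex $f$ (see also \cite{BV}). After the results of Nedev \cite{Ne}, Cabr\'e \cite{C} and Villegas \cite{V} for $N\le4$, the question was answered by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}. The recent preprint \cite{X} removes the convexity assumption for the Laplacian, with $f\in C^1$ and $C^3$ domains. See \cite{CS} for a survey.

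Erneta \cite{E1,E2} extended the estimates of \cite{CFRS} to linear operators $a_{ij}\partial_{ij}+b_i\partial_i$ with Lipschitz coefficients $a_{ij}$, assuming $f$ convex for the estimate at the boundary. Lipschitz coefficients are also assumed by Luo \cite{L}, who treats operators of $p$-Laplacian type. The proofs for general $f$ in these works insert test functions into an integral stability inequality. For a nondivergence operator, even the derivation of this inequality requires differentiating the coefficients (see \cite{E1}). We know of no published proof of assertion~(c) for nondivergence operators with H\"older coefficients, or for Pucci's operators in general domains.
\vspace{5pt}

We write $B(x,r)$ for the open ball with center $x$ and radius $r$, and set $B_r:=B(0,r)$, $\R^N_+:=\{x_N>0\}$ and $B_r^+:=B_r\cap\R^N_+$. The H\"older seminorm of order $\alpha$ on a set $E$ is denoted by $[\,\cdot\,]_{\alpha;E}$.

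\begin{definition}
\label{Definition:1.1}
\begin{enumerate}
\item[{\rm (i)}] A solution of \eqref{eq:1.1} is a function $u\in W^{2,2N}(\Omega)\subset C^1(\overline\Omega)$ which vanishes on $\partial\Omega$ and satisfies the equation almost everywhere.
\item[{\rm (ii)}] A continuous function $W$ is a supersolution of the equation in \eqref{eq:1.1} if, near each point of $\Omega$, it is the minimum of finitely many functions $w_i\in W^{2,N}$ satisfying $-F[w_i]\ge\lambda f(W)$ almost everywhere. It is a supersolution of problem \eqref{eq:1.1} if, in addition, $W\in C(\overline\Omega)$ and $W\ge0$ on $\partial\Omega$.
\item[{\rm (iii)}] A solution is minimal if it lies below every solution of \eqref{eq:1.1}.
\end{enumerate}
\end{definition}

The first theorem contains assertions (a)--(c).

\begin{theorem}
\label{Theorem:1.1}
Let $2\le N\le9$ and $\Lambda\ge1$. There exists $\epsilon=\epsilon(N,\Lambda)>0$ with the following property. Assume \eqref{eq:1.2}--\eqref{eq:1.4}, $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. Then there exists $\lambda^*\in(0,\infty)$ such that:
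\begin{itemize}
\item[{\rm (i)}] problem \eqref{eq:1.1} has a minimal solution $u_\lambda$ for $0<\lambda\le\lambda^*$, and $u_\lambda\to u_{\lambda^*}$ in $W^{2,2N}(\Omega)$ as $\lambda\uparrow\lambda^*$;
\item[{\rm (ii)}] problem \eqref{eq:1.1} has no solution for $\lambda>\lambda^*$.
\end{itemize}
\end{theorem}

\begin{remark}
\label{Remark:1.1}
{\rm (i)} If $A\in{\rm VMO}$, then the second condition in \eqref{eq:1.4} holds for every $\epsilon$ once $r_0$ is small. So the theorem applies to every uniformly elliptic operator $a_{ij}\partial_{ij}+b_i\partial_i$ with $a_{ij}\in{\rm VMO}$ and $b_i\in L^\infty$. It also applies to Bellman and Isaacs operators whose diffusion matrices stay within distance $\epsilon$ of $A$, and to Pucci's operators with ellipticity ratio close to $1$.
\newline
{\rm (ii)} The bound $N\le9$ is optimal by {\rm\cite{JL}}, and the smallness of $\epsilon$ cannot be dropped. Indeed, let $A=\kappa I+(1-\kappa)|x|^{-2}x\otimes x$ with $\kappa=9/(N-1)$. Then $\tr(AD^2u)$ acts on radial functions as the Laplacian of $\R^{10}$, so the extremal solution for $e^u$ in $B_1$ is $-2\log|x|$. We do not determine the largest admissible $\epsilon$.
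\end{remark}

Theorem~\ref{Theorem:1.1} follows from an estimate which is independent of the nonlinearity.

\begin{theorem}
\label{Theorem:1.2}
Let $2\le N\le9$ and $\Lambda\ge1$. There exist $\epsilon=\epsilon(N,\Lambda)>0$ and $\alpha=\alpha(N)>0$ such that, under \eqref{eq:1.2}--\eqref{eq:1.4}, every minimal solution $u$ of \eqref{eq:1.1} satisfies
$$
\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)},
$$
where $C$ depends only on $N$, $\Lambda$, $K$, $r_0$ and $\Omega$.
\end{theorem}

The estimates of \cite{CFRS,E1,E2} hold for stable solutions, and the interior ones need only $f\ge0$. This is no longer so for rougher coefficients. Consider
\begin{equation}
\label{eq:1.5}
-a(x)\Delta u=f(u)\quad\mbox{in}\quad B_1,\qquad u=0\quad\mbox{on}\quad\partial B_1.
\end{equation}
A solution is stable if the principal eigenvalue of the linearized operator is nonnegative, that is, if $\int a^{-1}f'(u)\psi^2\,dx\le\int|\nabla\psi|^2\,dx$ for all $\psi\in C_c^\infty(B_1)$.

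\begin{theorem}
\label{Theorem:1.3}
In each of the following cases there exist a coefficient $a$ with $1\le a\le6$, nonnegative functions $f_j\in C^\infty(\R)$ and stable solutions $u_j$ of \eqref{eq:1.5} with $f=f_j$ such that $u_j(0)/\|u_j\|_{L^1(B_1)}\to\infty$.
\begin{itemize}
\item[{\rm (i)}] $N\ge3$, $a\in{\rm VMO}$ and each $f_j$ is nondecreasing.
\item[{\rm (ii)}] $N\ge2$, $a\in W^{1,q}(B_1)$ for all $q<\infty$, and $|a(x)-a(y)|\le\omega(|x-y|)$. Here $\omega$ is any prescribed concave modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$.
\end{itemize}
\end{theorem}

By (ii), the Lipschitz condition in the interior estimate of \cite{E1} is optimal. By (i), Theorem~\ref{Theorem:1.2} cannot be deduced from stability.

We use instead a quantitative form of minimality (Lemma~\ref{Lemma:4.2}). If a supersolution is almost above $u$ on the boundary of a subdomain, then it cannot be far below $u$ on a ball inside. Otherwise we could glue it to $u$ minus a small Hopf barrier and obtain a supersolution below $u$. This argument involves no linearization and survives a passage to the limit. We apply it to a blow-up limit, obtained by combining the scaling method of Simon \cite{S} with the perturbative approach of Caffarelli \cite{Ca}. It shows that the limit is approximated by classical stable solutions of equations $-\Delta v=g(v)$, to which the interior estimate of \cite{CFRS} applies. At the boundary we use an energy estimate which needs only the monotonicity of $g$ (Lemma~\ref{Lemma:3.1}).

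Section~2 contains preliminary facts, and Section~3 the boundary energy estimate. In Section~4 we show that blow-up limits are constant. Theorems~\ref{Theorem:1.1} and \ref{Theorem:1.2} are proved in Section~5, and Theorem~\ref{Theorem:1.3} in Section~6.

\section{Preliminaries}
The letters $C$ and $c$ stand for positive constants which may change from one occurrence to the next. We denote by $\cP^+$ and $\cP^-$ Pucci's maximal and minimal operators, with fixed ellipticity constants.

\subsection{Monotone iteration}
We use two known results.
\begin{itemize}
\item[(L1)] There exists $\epsilon_1=\epsilon_1(N,\Lambda)>0$ with the following property. Let $\tilde A$ satisfy \eqref{eq:1.4} with $(2\Lambda,\epsilon_1)$ in place of $(\Lambda,\epsilon)$, and let $|b|\le K$. Then $w\mapsto\tr(\tilde AD^2w)+b\cdot\nabla w$ is an isomorphism from $Y:=W^{2,2N}(\Omega)\cap W^{1,2N}_0(\Omega)$ onto $L^{2N}(\Omega)$. The norm of its inverse is bounded in terms of $N,\Lambda,K,r_0,\Omega$. See \cite{CFL,DKL}.
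\item[(L2)] Let $B$ be a ball and $h\in L^N(B)$. Then there exists $z\in W^{2,N}_{\rm loc}(B)\cap C(\overline B)$ such that $\cP^+(D^2z)+|\nabla z|\le-h$ and $\|z\|_{L^\infty(B)}\le C\|h\|_{L^N(B)}$. See \cite[Lemma~3.1]{CCKS}.
\end{itemize}
From now on $\epsilon\le\min\{\epsilon_1/3,1/(2\Lambda)\}$. By \eqref{eq:1.3}, for any $u,v\in W^{2,N}$ we can write
$$
F[u]-F[v]=\tr(\tilde AD^2(u-v))+b\cdot\nabla(u-v),\qquad|\tilde A-A|\le\epsilon,\quad|b|\le K.
$$
Hence the weak and strong maximum principles \cite[Theorems~9.1 and 9.6]{GT} apply to $u-v$, and (L1) gives
\begin{equation}
\label{eq:2.1}
\|u-v\|_{W^{2,2N}(\Omega)}\le C\|F[u]-F[v]\|_{L^{2N}(\Omega)},\qquad u,v\in Y.
\end{equation}
The same estimate holds for $(1-t)\tr(AX)+tF$, uniformly in $t\in[0,1]$. By the method of continuity and the contraction principle, $F:Y\to L^{2N}(\Omega)$ is bijective.

\begin{lemma}
\label{Lemma:2.1}
If $W$ is a supersolution of problem \eqref{eq:1.1}, then \eqref{eq:1.1} has a minimal solution $u$, and $0\le u\le W$.
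\end{lemma}
{\bf Proof.}
Define $U_k\in Y$ by $U_0:=0$ and $-F[U_{k+1}]=\lambda f(U_k)$. The maximum principle gives $U_k\le U_{k+1}$.

We claim that $U\le W$ whenever $U\in Y$ and $-F[U]\le\lambda f(W)$. Suppose that $U-W$ has a positive maximum $m$, attained at $x_0\in\Omega$. Choose $w_i$ as in Definition~\ref{Definition:1.1} with $w_i(x_0)=W(x_0)$. Near $x_0$ we have $U-w_i\le U-W\le m$ and $F[U]\ge F[w_i]$. By the strong maximum principle $U-w_i=m$, and so $U-W=m$, near $x_0$. Thus $U-W\equiv m$, which contradicts the boundary condition.

By the claim and induction, $U_k\le W$ for all $k$. By \eqref{eq:2.1}, $U_k$ converges in $Y$ to a solution $u\le W$. Since $u$ does not depend on $W$ and every solution is a supersolution, $u$ is minimal.
$\Box$

\begin{lemma}
\label{Lemma:2.2}
Let $O$ be a bounded smooth convex domain and $S$ an open ball with $\overline S\subset O$. Then there exists $\zeta\in C^2(\R^N)$ such that
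\begin{equation}
\label{eq:2.2}
\{\zeta>0\}=O,\qquad\zeta\ge c\operatorname{dist}(\cdot,\partial O)\ \mbox{ in }O,\qquad\cP^-(D^2\zeta)>0\ \mbox{ on }\overline O\setminus S.
\end{equation}
\end{lemma}
{\bf Proof.}
Let $1-\rho$ be the gauge function of $O$ with respect to the center of $S$, and modify $\rho$ inside $S$ so that it is smooth and positive there. Since $\nabla\rho\ne0$ on $\overline O\setminus S$, we can take $\zeta=e^{M\rho}-1$ with $M$ large.
$\Box$

\subsection{Stable solutions for the Laplacian}
A solution $v\in C^2(D)$ of $-\Delta v=g(v)$ is stable if
$$
Q(\psi):=\int_D\big[|\nabla\psi|^2-g'(v)\psi^2\big]\,dx\ge0\qquad\mbox{for all}\quad\psi\in C^\infty_c(D).
$$
The following is \cite[Theorem~1.2]{CFRS}, after scaling and subtracting a constant.

\begin{proposition}
\label{Proposition:2.1}
Let $N\le9$. There exist $\alpha_0\in(0,1)$ and $C$, depending only on $N$, with the following property. If $g\in C^1(\R)$ is nonnegative and $v$ is a stable solution of $-\Delta v=g(v)$ in $B(x,r)$, then
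$$
[v]_{\alpha_0;B(x,r/2)}\le Cr^{-\alpha_0}\operatorname*{osc}_{B(x,r)}v.
$$
\end{proposition}
We fix $\alpha:=\alpha_0/2$.

\begin{lemma}
\label{Lemma:2.3}
Let $D$ be a bounded convex domain and $u\in C(\overline D)$. Let $g$ be nonnegative, nondecreasing and smooth near the range of $u$, and assume $-\Delta u\ge g(u)$ in the sense of distributions. Then there exists a stable solution $v\in C^\infty(D)\cap C(\overline D)$ of $-\Delta v=g(v)$ such that $v=u$ on $\partial D$ and $u-v$ is nonnegative and superharmonic.
\end{lemma}
{\bf Proof.}
Let $v_0$ be harmonic and $-\Delta v_{k+1}=g(v_k)$, all with boundary values $u$. Then $v_k$ increases to a solution $v\le u$, and $-\Delta(u-v)\ge g(u)-g(v)\ge0$.

Suppose that $v$ is not stable. Then $-\Delta-g'(v)$ has a negative first eigenvalue $-\mu$ on some smooth subdomain $D'\Subset D$. Let $\phi\ge0$ be the eigenfunction, extended by zero. For small $t>0$,
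$$
-\Delta(v-t\phi)\ge g(v)-t(g'(v)-\mu)\phi\ge g(v-t\phi)\quad\mbox{in}\quad D.
$$
By induction $v_k\le v-t\phi$ for all $k$, which is absurd.
$\Box$

\section{Uniform estimates in half balls}
In this section we estimate the energy of a stable solution near a flat boundary. The first part of the proof uses the classical test function $(\partial_Nv)^-$. The second part is the computation with $x\cdot\nabla v$ from \cite{CC,CFRS}, which we repeat because $g'$ may be unbounded at $0$.

\begin{lemma}
\label{Lemma:3.1}
Let $3\le N\le9$. Let $g\in C^\infty((0,1])$ be nonnegative and nondecreasing, with $tg'(t)$ bounded. Let $v$ be a stable solution of $-\Delta v=g(v)$ in $B_1^+$ such that $0<v\le1$ and $v$ vanishes continuously on $B_1\cap\{x_N=0\}$. Then
\begin{equation}
\label{eq:3.1}
\int_{B_{1/2}^+}|\nabla v|^2\,dx+\int_{B_{1/4}^+}\frac{(x\cdot\nabla v)^2}{|x|^N}\,dx\le C\|v\|_{L^1(B_1^+)}^{1/4},
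\end{equation}
where $C$ depends only on $N$.
\end{lemma}
{\bf Proof.}
Set $V:=g'(v)\ge0$, $\mu:=\|v\|_{L^1(B_1^+)}$ and $E(r):=\int_{B_r^+}|\nabla v|^2\,dx$. For $r<1$ we have $v\in W^{2,q}(B_r^+)$ for all $q<\infty$. By Hopf's lemma, $\partial_Nv>0$ on the flat boundary, so $x_NV$ is bounded in $B_r^+$. By Fatou's lemma, $Q\ge0$ on $H^1_0(B_1^+)$.

We test the equations $-\Delta v=g(v)$ and $\Delta(v^2/2)=|\nabla v|^2-vg(v)$ with $x_N$ times a cutoff function. This gives
\begin{equation}
\label{eq:3.2}
\int_{B_{3/4}^+}x_N\big[g(v)+|\nabla v|^2\big]\,dx\le C\mu.
\end{equation}

Let $1/2\le r<r'\le3/4$ and $d:=r'-r$. Take $\eta\in C_c^\infty(B_{r'})$ with $0\le\eta\le1$, $\eta=1$ in $B_r$ and $d|\nabla\eta|+d^2|D^2\eta|\le C$. For $0<s\le1$ set $\chi(x):=s\chi_0(x_N/s)$, where $\chi_0$ is smooth and concave, $\chi_0(t)=t$ for $t\le1$, and $\chi_0$ is constant for $t\ge2$. Let $h:=\max\{-\partial_Nv,0\}$. Integrating $\partial_N(g(v)\chi\eta^2)$ and using \eqref{eq:3.2}, we obtain
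\begin{equation}
\label{eq:3.3}
\int_{\{x_N<s\}}g(v)\eta^2\,dx\le\int Vh\chi\eta^2\,dx+Cd^{-1}\mu.
\end{equation}
The function $h\eta$ has compact support in $B_1^+$. Testing $\Delta\partial_Nv+V\partial_Nv=0$ with $h\eta^2$, we find $Q(h\eta)=\|h\nabla\eta\|_2^2$. Also $Q(\chi\eta)\le\|\nabla(\chi\eta)\|_2^2$, since $V\ge0$. The Cauchy--Schwarz inequality for the bilinear form of $Q$ then yields
\begin{align*}
\int Vh\chi\eta^2\,dx&=-\int h\eta\,\Delta(\chi\eta)\,dx-Q(h\eta,\chi\eta)\\
&\le\int h\eta\,|\Delta(\chi\eta)|\,dx+\|h\nabla\eta\|_2\|\nabla(\chi\eta)\|_2\\
&\le Cs^{-1}\mu^{1/2}+Cd^{-2}s^{1/2}E(r')^{1/2}.
\end{align*}
Here the term containing $\Delta\chi$, which is $O(s^{-1})$ and supported in $\{s\le x_N\le2s\}$, was estimated by \eqref{eq:3.2}. Again by \eqref{eq:3.2}, the integral of $g(v)\eta^2$ over $\{x_N\ge s\}$ is at most $C\mu/s$. Since $v\le1$ and $\mu\le C$, we deduce from \eqref{eq:3.3} and Young's inequality that
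$$
E(r)\le\int vg(v)\eta^2\,dx+\frac12\int v^2\Delta(\eta^2)\,dx\le\frac12E(r')+Cd^{-4}\big(s+s^{-1}\mu^{1/2}\big).
$$
The standard iteration in $r$ gives $E(1/2)\le C(s+s^{-1}\mu^{1/2})$. Taking $s=\min\{1,\mu^{1/4}\}$, we obtain $E(1/2)\le C\mu^{1/4}$.

Next, $z:=x\cdot\nabla v$ vanishes on the flat boundary and satisfies $\Delta z+Vz=2\Delta v$. Let $\eta$ now be any Lipschitz function with compact support in $B_1$. By Hardy's inequality we may test this equation with $z\eta^2$, and $Q(z\eta)\ge0$ becomes $2\int z\eta^2\Delta v\,dx\le\int z^2|\nabla\eta|^2\,dx$. The field $2z\nabla v-|\nabla v|^2x$ is tangent to the flat boundary, and its divergence is $2z\Delta v-(N-2)|\nabla v|^2$. Therefore
$$
\int\Big\{\big[(N-2)\eta^2+x\cdot\nabla(\eta^2)\big]|\nabla v|^2-2z\nabla v\cdot\nabla(\eta^2)-z^2|\nabla\eta|^2\Big\}\,dx\le0.
$$
Take $\eta=\max\{|x|,\rho\}^{-(N-2)/2}\eta_0$, where $\eta_0\in C_c^\infty(B_{1/2})$ equals $1$ in $B_{1/4}$. The integrand is nonnegative in $B_\rho^+$, and it equals $\frac14(N-2)(10-N)|x|^{-N}z^2$ in $B_{1/4}^+\setminus B_\rho$. Letting $\rho\to0$, we bound the second integral in \eqref{eq:3.1} by $CE(1/2)$.
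$\Box$

\section{Blow-up limits}
Let $2\le N\le9$, and let $H$ be $\R^N$ or $\R^N_+$. Let $\Omega_j$ be open sets such that each compact subset of $H$ lies in $\Omega_j$ for large $j$. Let $u_j\in W^{2,N}_{\rm loc}(\Omega_j)$ solve $-F_j[u_j]=f_j(u_j)$, where $f_j$ satisfies \eqref{eq:1.2}. Throughout this section we assume the following.
\begin{itemize}
\item[(B1)] $F_j(0,0,x)=0$ and $F_j(X,\xi,x)-F_j(X',\xi',x)\le\cP^+(X-X')+K_j|\xi-\xi'|$, where $K_j\to0$. Moreover, $F_j[\varphi]\to\Delta\varphi$ in $L^N_{\rm loc}$ for every $C^2$ function $\varphi$ on an open subset of $H$.
\item[(B2)] If $W$ is a supersolution of the equation of $u_j$, and $W=u_j$ outside a compact subset of $\Omega_j$, then $W\ge u_j$.
\item[(B3)] $u_j\to u$ locally uniformly in $H$, and $[u]_{\alpha;H}<\infty$. If $H=\R^N_+$, then $u\ge0$ in $H$ and $u=0$ on $\partial H$.
\end{itemize}

\begin{proposition}
\label{Proposition:4.1}
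Under {\rm (B1)--(B3)} the function $u$ is constant.
\end{proposition}

By Helly's theorem we may assume that $f_j$ converges pointwise to a nondecreasing function $f:\R\to[0,\infty]$. Set $T:=\sup_Hu$. The function $f$ may have jumps and may be infinite at $T$, so at first we only have the following information.

\begin{lemma}
\label{Lemma:4.1}
Let $t<T$. Then $f(t)<\infty$ and, in the sense of distributions,
$$
-\Delta u\ge f(t)\quad\mbox{in}\quad\{u>t\},\qquad-\Delta u\le f(t)\quad\mbox{in}\quad\{u<t\}.
$$
In particular $u$ is superharmonic.
\end{lemma}
{\bf Proof.}
Let $M<f(t)$. On a compact subset of $\{u>t\}$ we have $-F_j[u_j]\ge M$ for large $j$. By (B1) and the stability of viscosity supersolutions \cite[Theorem~3.8]{CCKS}, $-\Delta u\ge M$ in $\{u>t\}$ in the viscosity sense, and hence in the sense of distributions. This cannot hold for all $M$, since $\{u>t\}$ is nonempty. The upper bound is proved in the same way.
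$\Box$
\vspace{5pt}

The next lemma is the only place where minimality is used.

\begin{lemma}
\label{Lemma:4.2}
Let $S\Subset D\Subset O\Subset H$, where $D$ is open and $S$, $O$, $\zeta$ are as in Lemma~{\rm\ref{Lemma:2.2}}. Let $\delta>0$, and let $w\in C^2(D)\cap C(\overline D)$ satisfy
$$
\max_{\overline D}w<T,\qquad-\Delta w\ge f(w)\quad\mbox{in}\quad D,\qquad w\ge u-\delta\zeta\quad\mbox{on}\quad\partial D.
$$
Then $\min_{\overline S}(u-w)\le\delta\max\zeta$.
\end{lemma}
{\bf Proof.}
Suppose not. We increase $\delta$ slightly, then shrink $D$ slightly, and then choose $\tau>0$ small. In this way we may assume that $w$ is $C^2$ near $\overline D$ and that
\begin{equation}
\label{eq:4.1}
w-2\tau>u-\delta\zeta\quad\mbox{on}\quad\partial D,\qquad w<u-\delta\zeta\quad\mbox{on}\quad\overline S.
\end{equation}
There are finitely many points $t_i<T$ such that, for every $t$ in the range of $w$, the interval $[t-\tau/2,t]$ contains one of them. With $\gamma_j:=\max_i|f_j(t_i)-f(t_i)|\to0$, monotonicity gives
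$$
f_j(w-\tau/2)\le f(w)+\gamma_j\quad\mbox{in}\quad D.
$$
Let $h_j:=|F_j[w]-\Delta w|+\gamma_j$ in $D$ and $h_j:=0$ elsewhere. By (B1), $h_j\to0$ in $L^N$. Let $z_j$ be given by (L2) for $h_j$ on a fixed ball containing $\overline D$, and set $w_j:=w-\tau+z_j$. For large $j$ we have $|z_j|\le\tau/2$, and
\begin{equation}
\label{eq:4.2}
-F_j[w_j]\ge-F_j[w]+h_j\ge f(w)+\gamma_j\ge f_j(w_j)\quad\mbox{in}\quad D.
\end{equation}
By \eqref{eq:2.2} and $K_j\to0$, we also have, for large $j$,
\begin{equation}
\label{eq:4.3}
-F_j[u_j-\delta\zeta]\ge f_j(u_j)+\delta\big(\cP^-(D^2\zeta)-K_j|\nabla\zeta|\big)\ge f_j(u_j)
\end{equation}
in a neighborhood of $\overline O\setminus S$. Define
$$
W:=\min\{u_j-\delta\zeta,\,w_j\}\quad\mbox{in}\quad D,\qquad W:=\min\{u_j-\delta\zeta,\,u_j\}\quad\mbox{in}\quad\Omega_j\setminus D.
$$
By \eqref{eq:4.1}, for large $j$ we have $W=u_j-\delta\zeta$ near $\partial D$ and $W=w_j$ near $\overline S$. Moreover $W\le u_j$ in $\Omega_j$ and $W\le w_j$ in $D$. Since $f_j$ is nondecreasing, \eqref{eq:4.2} and \eqref{eq:4.3} show that $W$ is a supersolution. But $W=u_j$ outside $O$ and $W<u_j$ in $O$. This contradicts (B2).
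$\Box$

\begin{lemma}
\label{Lemma:4.3}
Let $B(x,3r)\subset H$ and $D:=B(x,r)$. The following hold with constants independent of $x$, $r$ and $\delta>0$.
\begin{itemize}
\item[{\rm (i)}] Let $v\in C^2(D)\cap C(\overline D)$ be such that $v=u$ on $\partial D$, $u-v$ is superharmonic and $-\Delta v\ge f(v-\delta)$. Then
$$
\int_{B(x,r/2)}|u-v|\,dy\le C\delta r^N.
$$
\item[{\rm (ii)}] $[u]_{\alpha_0;B(x,r/2)}\le Cr^{\alpha-\alpha_0}$.
\end{itemize}
\end{lemma}
{\bf Proof.}
To prove (i), note that $v\le u$. We apply Lemma~\ref{Lemma:4.2} to $w=v-\delta$, with $O=B(x,2r)$, $S=B(x,r/8)$ and a rescaled copy of a fixed barrier. It gives a point $y\in\overline S$ with $(u-v)(y)\le C\delta$. Assertion~(i) follows from the mean value inequality for $u-v$ on $B(y,3r/4)\supset B(x,r/2)$.

To prove (ii), let $m:=\max_{\overline D}u$ and
$$
g(t):=\int f(\min\{t-s,\,m-\delta\})\,\rho(s)\,ds,
$$
where $\rho\in C_c^\infty(\delta,2\delta)$ is a probability density. Then $g$ is smooth, nonnegative and nondecreasing, and $f(t-2\delta)\le g(t)\le f(t-\delta)$ for $t\le m$. By Lemma~\ref{Lemma:4.1}, $-\Delta u\ge g(u)$ in $D$. Let $v$ be the stable solution given by Lemma~\ref{Lemma:2.3}. Its range is contained in that of $u$, so Proposition~\ref{Proposition:2.1} yields $[v]_{\alpha_0;B(x,r/2)}\le Cr^{\alpha-\alpha_0}$. By (i), $v\to u$ in $L^1(B(x,r/2))$ as $\delta\to0$, and (ii) follows.
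$\Box$
\vspace{5pt}

Subtracting a constant destroys the boundary condition. Near $\partial H$ we use a dilation instead.

\begin{lemma}
\label{Lemma:4.4}
Assume $H=\R^N_+$ and $0<T<\infty$, and let $R>0$. Then $u$ is the limit in $L^1(B_R^+)$ of stable solutions $v$ of equations $-\Delta v=g(v)$ in $B_R^+$ with $0<v\le u$. Each $g$ belongs to $C^\infty((0,T])$ and is nonnegative and nondecreasing, with $tg'(t)$ bounded.
\end{lemma}
{\bf Proof.}
Since $u$ is superharmonic, $u>0$ in $H$. By (B3), $u<T/2$ in a strip along $\partial H$. There $\Delta u$ is bounded by Lemma~\ref{Lemma:4.1}, so $u$ is $C^1$ up to $\partial H$. Hence $u/x_N$ extends continuously to $\overline H$, and
\begin{equation}
\label{eq:4.4}
|u(x)-\theta^2u(x/\theta)|\le\delta_\theta\,x_N\quad\mbox{in}\quad B_R^+,\qquad\mbox{where}\quad0<\delta_\theta\to0\ \mbox{ as }\ \theta\uparrow1.
\end{equation}

Let $9/10<\theta<1$ and $g(t):=\int f(st)\rho(s)\,ds$, where $\rho\in C_c^\infty(\theta^2,1)$ is a probability density. This function is smooth in a neighborhood of $(0,T]$ and has the stated properties. Moreover $g(t)\ge f(\theta^2t)$, and $-\Delta u\ge g(u)$ by Lemma~\ref{Lemma:4.1}. For small $\sigma>0$, let $v_\sigma$ be given by Lemma~\ref{Lemma:2.3} in $D_\sigma:=B_R\cap\{x_N>\sigma\}$. The function $w(x):=\theta^2v_\sigma(x/\theta)$ satisfies
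$$
w\le\theta^2T<T,\qquad-\Delta w=g(v_\sigma(x/\theta))\ge f(w)\quad\mbox{in}\quad\theta D_\sigma.
$$
By \eqref{eq:4.4}, $w\ge u-\delta_\theta x_N$ on $\partial(\theta D_\sigma)$.

Fix a bounded smooth convex domain $O$ with $B_{2R}^+\subset O\subset H$. Let $\zeta$ be the barrier for $O$ and $S=B(Re_N/2,R/8)$. We translate $O$, $S$ and $\zeta$ by $\sigma e_N/4$. The translated domain is compactly contained in $H$, and the translated barrier is at least $cx_N$ on $\theta\overline{D_\sigma}$, with $c$ independent of $\sigma$ and $\theta$. Lemma~\ref{Lemma:4.2} gives a point $x$ in the translate of $\overline S$ with $u(x)-w(x)\le C\delta_\theta$. By \eqref{eq:4.4} we get $(u-v_\sigma)(x/\theta)\le C\delta_\theta$, and so
\begin{equation}
\label{eq:4.5}
\min_{\overline{B(Re_N/2,R/4)}}(u-v_\sigma)\le C\delta_\theta.
\end{equation}

Along a sequence $\sigma\to0$, $v_\sigma$ converges in $C^1_{\rm loc}(B_R^+)$ to a function $v\le u$. It is positive, because it lies above the harmonic function in $B_R^+$ with boundary values $u$. Hence $v$ is a stable solution of $-\Delta v=g(v)$. The function $u-v$ is bounded, nonnegative and superharmonic, and it inherits \eqref{eq:4.5}. By the weak Harnack inequality, $u-v\to0$ in $L^1(B_R^+)$ as $\theta\uparrow1$.
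$\Box$
\vspace{5pt}

\noindent
{\bf Proof of Proposition~\ref{Proposition:4.1}.}
If $H=\R^N$, we let $r\to\infty$ in Lemma~\ref{Lemma:4.3}~(ii). So let $H=\R^N_+$ and suppose that $u\not\equiv0$. Set
$$
t_\infty:=\lim_{L\to\infty}\sup_{\{x_N>L\}}u\in[0,\infty].
$$

We first show that
\begin{equation}
\label{eq:4.6}
f(t)=0\quad\mbox{for}\quad t<t_\infty.
\end{equation}
By Lemma~\ref{Lemma:4.3}~(ii), the oscillation of $u$ on $B(x,\rho)$ tends to zero as $x_N\to\infty$, for each fixed $\rho$. Hence $\{u>t\}$ contains a ball of any given radius $\rho$. On this ball, Lemma~\ref{Lemma:4.1} and comparison with a paraboloid give $f(t)\rho^2\le C\operatorname{osc}u\le C\rho^\alpha$. This proves \eqref{eq:4.6}.

Let $B(x,3r)\subset H$, and let $h$ be harmonic in $B(x,r)$ with boundary values $u$. By \eqref{eq:4.6} and Lemma~\ref{Lemma:4.3}~(i),
\begin{equation}
\label{eq:4.7}
\int_{B(x,r/2)}|u-h|\,dy\le C\delta r^N\qquad\mbox{if}\quad u<t_\infty+\delta\ \mbox{ on }\ \overline{B(x,r)}.
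\end{equation}
If $t_\infty=\infty$, this shows that $u$ is harmonic. Since $0\le u\le Cx_N^\alpha$, odd reflection and Liouville's theorem then give $u\equiv0$. Thus $t_\infty<\infty$, and the bound $u\le Cx_N^\alpha$ implies $T<\infty$.

We apply Lemma~\ref{Lemma:3.1} to $T^{-1}v(R\,\cdot)$, where $v$ is given by Lemma~\ref{Lemma:4.4}. (If $N=2$, from here on we regard $u$ and $v$ as functions on $\R^3_+$ which do not depend on the first variable. This preserves stability.) By lower semicontinuity, for all $R>0$,
\begin{equation}
\label{eq:4.8}
R^{2-N}\int_{B_{R/2}^+}|\nabla u|^2\,dx+\int_{B_{R/4}^+}\frac{(x\cdot\nabla u)^2}{|x|^N}\,dx
\le C\Big(R^{-N}\int_{B_R^+}u\,dx\Big)^{1/4}.
\end{equation}
The right-hand side is bounded. Hence, along a sequence $R\to\infty$, the functions $u(R\,\cdot)$ converge weakly in $H^1_{\rm loc}(\overline H)$, and strongly in $L^1_{\rm loc}(\overline H)$, to a bounded function $u_\infty$ with zero trace on $\partial H$.

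For every $\delta>0$, estimate \eqref{eq:4.7} applies to the ball $B(Rx,Rr)$ when $R$ is large. So $u_\infty$ is locally an $L^1$ limit of harmonic functions, and it is harmonic. By reflection, $u_\infty\equiv0$. Therefore the right-hand side of \eqref{eq:4.8} tends to zero along our sequence, and $x\cdot\nabla u=0$ in $H$. Since $u$ is continuous and $u(0)=0$, we get $u\equiv0$, a contradiction.
$\Box$

\section{Proofs of Theorems~\ref{Theorem:1.1} and \ref{Theorem:1.2}}
{\bf Proof of Theorem~\ref{Theorem:1.2}.}
We absorb $\lambda$ into $f$. We claim that, if $\epsilon=\epsilon(N,\Lambda)$ is small, then minimal solutions satisfy
\begin{equation}
\label{eq:5.1}
[u]_{\alpha;\Omega}\le C\|u\|_{L^\infty(\Omega)}.
\end{equation}
Suppose not. Then for each large $j$ there are $K$, $r_0$ and $\Omega$, depending on $j$, such that the ratio $[u]_{\alpha;\Omega}/\|u\|_{L^\infty(\Omega)}$ is unbounded among the minimal solutions of the problems with $\epsilon=1/j$.

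For such a solution choose $x_0,y_0\in\Omega$ with
$$
|u(x_0)-u(y_0)|\ge M/2,\qquad\mbox{where}\quad\rho:=|x_0-y_0|>0,\quad M:=\rho^\alpha[u]_{\alpha;\Omega}.
$$
Since $\rho^\alpha\le2\|u\|_{L^\infty(\Omega)}/[u]_{\alpha;\Omega}$, we can choose the solution so that $j\rho\le r_0$, $K\rho\le1/j$, and $\rho^{-1}\Omega$ satisfies the interior and exterior ball conditions with radius $j$.

Along a subsequence, $\rho^{-1}\operatorname{dist}(x_0,\partial\Omega)$ either tends to infinity or stays bounded. In the first case let $\bar x:=x_0$. In the second let $\bar x\in\partial\Omega$ be a point nearest to $x_0$. In $\Omega_j:=\rho^{-1}(\Omega-\bar x)$ define
\begin{gather*}
u_j(x):=\frac{u(\bar x+\rho x)-u(\bar x)}M,\qquad f_j(t):=\frac{\rho^2}Mf(u(\bar x)+Mt),\\
F_j(X,\xi,x):=\frac{\rho^2}MF\Big(\frac M{\rho^2}X,\frac M\rho\xi,\bar x+\rho x\Big).
\end{gather*}
Then $-F_j[u_j]=f_j(u_j)$, $u_j(0)=0$ and $[u_j]_{\alpha;\Omega_j}\le1$. The oscillation of $u_j$ on a fixed ball is at least $1/2$. Along a further subsequence, $\Omega_j$ converges locally to $\R^N$ or to a half space, and $u_j$ converges locally uniformly to a nonconstant function. In the second case we extend $u_j$ by zero, and we see that the limit is nonnegative and vanishes on the boundary of the half space.

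The operator $F_j$ satisfies \eqref{eq:1.3} with the matrix $A_j(x):=A(\bar x+\rho x)$ and with $1/j$ in place of both $\epsilon$ and $K$. The mean oscillation of $A_j$ is at most $1/j$ on balls of radius at most $j$. So we may assume that $A_j$ converges in $L^N_{\rm loc}$ to a constant positive definite matrix. After a linear change of variables this matrix is $I$, and the limit domain is $\R^N$ or $\R^N_+$. Thus (B1) and (B3) hold, and (B2) follows from Lemma~\ref{Lemma:2.1}. This contradicts Proposition~\ref{Proposition:4.1}, and \eqref{eq:5.1} is proved.

Let $m:=\max u>0$. By \eqref{eq:5.1} there exists $\rho_0=\rho_0(N,\Lambda,K,r_0,\Omega)>0$ such that
\begin{equation}
\label{eq:5.2}
u\ge m/2\quad\mbox{on a ball of radius $\rho_0$ contained in $\Omega$}.
\end{equation}
Hence $m\le C\|u\|_{L^1(\Omega)}$. Together with \eqref{eq:5.1} this proves the theorem.
$\Box$
\vspace{5pt}

\noindent
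{\bf Proof of Theorem~\ref{Theorem:1.1}.}
Let $\lambda^*$ be the supremum of those $\lambda$ for which \eqref{eq:1.1} has a solution. The function $z\in Y$ with $-F[z]=1$ is a supersolution when $\lambda f(\max z)\le1$, so $\lambda^*>0$. By Lemma~\ref{Lemma:2.1}, the minimal solution $u_\lambda$ exists for $0<\lambda<\lambda^*$ and is nondecreasing in $\lambda$.

Let $m_\lambda:=\max u_\lambda>0$. Comparing $u_\lambda$ with a paraboloid on the ball in \eqref{eq:5.2}, we obtain
$$
\lambda f(m_\lambda/2)\le Cm_\lambda.
$$
Since $\inf_{t>0}f(t)/t>0$, this gives $\lambda^*<\infty$. Since $f(t)/t\to\infty$, it also shows that $m_\lambda$ stays bounded as $\lambda\uparrow\lambda^*$. By \eqref{eq:2.1}, $u_\lambda$ converges in $Y$ to a solution with $\lambda=\lambda^*$. By Lemma~\ref{Lemma:2.1}, every solution with $\lambda=\lambda^*$ lies above all the $u_\lambda$, so the limit is minimal.
$\Box$

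\section{Proof of Theorem~\ref{Theorem:1.3}}
Set $r:=|x|$ and $r_j:=4^{-j}$ for $j\ge1$. In both cases $a$ is radial, and $u_j$ is the radial solution of
$$
-\Delta u_j=G_j(r)\quad\mbox{in}\quad B_1,\qquad u_j=0\quad\mbox{on}\quad\partial B_1,
$$
where $G_j\ge0$, and $aG_j$ is a positive constant for $r\le r_j$ and vanishes near $r=1$. Then
$$
p(r):=-u_j'(r)=r^{1-N}\int_0^rG_j(s)s^{N-1}\,ds>0.
$$
So we can define $f_j$ by $f_j(u_j(r))=a(r)G_j(r)$ and extend it by constants. The potential in the stability inequality is
$$
V:=a^{-1}f_j'(u_j)=-\frac{(aG_j)'}{ap}.
$$
Integrating along rays, we see that $u_j$ is stable provided that
\begin{equation}
\label{eq:6.1}
\int_0^1\big[(\psi')^2-V\psi^2\big]r^{N-1}\,dr\ge0\qquad\mbox{for all $\psi\in C^1([0,1])$ with $\psi(1)=0$}.
\end{equation}

\noindent
{\bf Proof of assertion (i).}
Let $\ell_j:=r_j/(8N)$ and
$$
h_j(r):=\min\Big\{1,\,2^{-j}\log^+\frac{\ell_j}{|r-r_j|}\Big\},\qquad a:=1+5\sum_{j\ge1}h_j.
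$$
The functions $h_j$ are continuous and have disjoint compact supports. The function $\log\big||x|-1\big|$ belongs to ${\rm BMO}(\R^N)$. Dilations preserve the BMO seminorm, and truncations increase it at most by a fixed factor. Hence $\|h_j\|_{\rm BMO}\le C2^{-j}$, and $a\in{\rm VMO}$.

We have $a=6$ on an interval $I_j=[r_j,r_j+\tau_j]$ with $0<\tau_j<\ell_j$. Also $a=1$ for $r_j/2<r<r_j-\ell_j$, a region which fills at least $3/4$ of $B_{r_j}$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ near $[0,r_j]$ and $\chi=0$ near $[r_j+\tau_j,1]$. Set $G_j:=\chi/a$.

Then $f_j$ is smooth and nondecreasing, $V=|\chi'|/(6p)$, and $r^{N-1}p\ge3r_j^N/(4N)$ for $r\ge r_j$. Consequently
$$
\int_0^1Vr\,dr\le\frac{4N}{18}\Big(1+\frac1{8N}\Big)^N\le\frac N3\le N-2.
$$
By the Cauchy--Schwarz inequality,
$$
(N-2)r^{N-2}\psi(r)^2\le\int_0^1(\psi')^2s^{N-1}\,ds.
$$
These two estimates give \eqref{eq:6.1}. Finally, $u_j(0)\ge cr_j^2$ and $\|u_j\|_{L^1(B_1)}\le C\|G_j\|_{L^1(B_1)}\le Cr_j^N$. Since $N\ge3$, assertion~(i) follows.
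$\Box$
\vspace{5pt}

\noindent
{\bf Proof of assertion (ii).}
Fix smooth functions $P,q,\chi:\R\to[0,1]$ such that
\begin{gather*}
P\in C_c^\infty(0,3),\qquad P'\ge0\ \mbox{ on }[0,2],\qquad q\in C_c^\infty(1,2),\qquad\int qP'\,dt>0,\\
\chi=1\ \mbox{ on }(-\infty,0],\qquad\chi=0\ \mbox{ on }[1,\infty).
\end{gather*}
Let $L\ge1$ be large and let $\tau_j\in(0,r_j/(4L))$ be small, to be chosen below. With $t_j:=(r-r_j)/\tau_j$, define
$$
\gamma_j(r):=\frac{L\tau_j}{r_j}P(t_j),\qquad a:=\exp\sum_{j\ge1}\gamma_j,\qquad
G_j(r):=\frac{\chi(t_j)}{r_j^N\,a(r)}+\frac{q(t_j)}{r_j^{N-1}\tau_j}.
$$
The intervals $I_j:=[r_j,r_j+3\tau_j]$ are disjoint. Thus $1\le a\le2$, the function $a$ is smooth away from the origin, and $f_j$ is smooth and nonnegative. Moreover $V=0$ outside $I_j$. In the rest of the proof $c$ and $C$ do not depend on $j$, $\tau_j$ or $L$.

We have $c\le r^{N-1}p\le C$ for $r\ge r_j$. Since $p'=G_j-(N-1)p/r$, we have $|p'|\le Cr_j^{-N}$ at both endpoints of $I_j$. Differentiating the same relation, we find
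$$
-r^{1-N}(r^{N-1}p')'-Vp=G_j\gamma_j'-\frac{N-1}{r^2}\,p\qquad\mbox{on}\quad I_j.
$$
Write $\psi=p\eta$ on $I_j$. An integration by parts gives
\begin{align*}
J:={}&\int_{I_j}\big[(\psi')^2-V\psi^2\big]r^{N-1}\,dr\\
={}&\int_{I_j}\Big[p^2(\eta')^2+\Big(G_j\gamma_j'-\frac{N-1}{r^2}\,p\Big)p\eta^2\Big]r^{N-1}\,dr+\Big[r^{N-1}pp'\eta^2\Big]_{\partial I_j}.
\end{align*}
On $I_j$ we have $G_j\gamma_j'\ge0$, and $\int_{I_j}G_j\gamma_j'\,dr\ge cLr_j^{-N}$. Therefore
$$
r_j^NJ\ge cr_j\int_{I_j}(\eta')^2\,dr+cL\min_{I_j}\eta^2-C\max_{I_j}\eta^2.
$$
Since $\max\eta^2\le2\min\eta^2+6\tau_j\int_{I_j}(\eta')^2\,dr$, we can fix $L$ so large that $J\ge0$ whenever $\tau_j/r_j$ is small enough. This proves \eqref{eq:6.1}. Furthermore,
$$
\|u_j\|_{L^1(B_1)}\le C,\qquad u_j(0)\ge c\int_{r_j}^1r^{1-N}\,dr\to\infty.
$$

It remains to choose $\tau_j$. By the concavity of $\omega$,
$$
|\gamma_j(r)-\gamma_j(s)|\le\frac{CL}{r_j}\min\{|r-s|,\tau_j\}\le\frac{CL\tau_j}{r_j\,\omega(\tau_j)}\,\omega(|r-s|).
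$$
The last coefficient tends to zero as $\tau_j\to0$, and so does $\|\gamma_j\|_{W^{1,j}(B_1)}$. We take $\tau_j$ so small that both are at most $2^{-j-1}$. Then $|a(x)-a(y)|\le\omega(|x-y|)$ and $a$ belongs to $W^{1,s}(B_1)$ for every $s<\infty$. This proves assertion~(ii).
$\Box$

\begin{thebibliography}{99}
\bibitem{B} H. Brezis, Is there failure of the inverse function theorem?, in: Morse Theory, Minimax Theory and Their Applications to Nonlinear Differential Equations, Int. Press, 2003, 23--33.
\bibitem{BV} H. Brezis and J. L. V\'azquez, Blow-up solutions of some nonlinear elliptic problems, Rev. Mat. Univ. Complut. Madrid {\bf 10} (1997), 443--469.
\bibitem{C} X. Cabr\'e, Regularity of minimizers of semilinear elliptic problems up to dimension 4, Comm. Pure Appl. Math. {\bf 63} (2010), 1362--1380.
\bibitem{CS} X. Cabr\'e, Stable solutions to reaction-diffusion elliptic problems, arXiv:2603.03161.
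\bibitem{CC} X. Cabr\'e and A. Capella, Regularity of radial minimizers and extremal solutions of semilinear elliptic equations, J. Funct. Anal. {\bf 238} (2006), 709--733.
\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, Acta Math. {\bf 224} (2020), 187--252.
\bibitem{Ca} L. A. Caffarelli, Interior a priori estimates for solutions of fully nonlinear equations, Ann. of Math. {\bf 130} (1989), 189--213.
\bibitem{CCKS} L. Caffarelli, M. G. Crandall, M. Kocan and A. \'Swi\c{e}ch, On viscosity solutions of fully nonlinear equations with measurable ingredients, Comm. Pure Appl. Math. {\bf 49} (1996), 365--397.
\bibitem{CFL} F. Chiarenza, M. Frasca and P. Longo, $W^{2,p}$-solvability of the Dirichlet problem for nondivergence elliptic equations with VMO coefficients, Trans. Amer. Math. Soc. {\bf 336} (1993), 841--853.
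\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems, Arch. Rational Mech. Anal. {\bf 58} (1975), 207--218.
\bibitem{DKL} H. Dong, N. V. Krylov and X. Li, On fully nonlinear elliptic and parabolic equations with VMO coefficients in domains, St. Petersburg Math. J. {\bf 24} (2013), 39--69.
\bibitem{E1} I. U. Erneta, Stable solutions to semilinear elliptic equations for operators with variable coefficients, arXiv:2206.01572.
\bibitem{E2} I. U. Erneta, Boundary H\"older continuity of stable solutions to semilinear elliptic problems in $C^{1,1}$ domains, arXiv:2305.07062.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
\bibitem{JL} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, Arch. Rational Mech. Anal. {\bf 49} (1973), 241--269.
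\bibitem{L} W. Luo, Stable solutions to $p$-Laplacian type equations with variable coefficients, arXiv:2611.00730.
\bibitem{Ne} G. Nedev, Regularity of the extremal solution of semilinear elliptic equations, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 330} (2000), 997--1002.
\bibitem{S} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations {\bf 5} (1997), 391--407.
\bibitem{V} S. Villegas, Boundedness of extremal solutions in dimension 4, Adv. Math. {\bf 235} (2013), 126--133.
\bibitem{X} Boundary regularity without convexity and finite Morse index bounds, preprint, arXiv:2612.47311.
\end{thebibliography}
\end{document}
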